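# Singularities of instantons have codimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Tian's regularity conjecture for limits of Ω-anti-self-dual instantons: the limit extends smoothly outside a closed set of Hausdorff codimension at least six. The result holds for every smooth metric, every smooth closed form Ω and every compact structure group. In particular it applies to $G_2$- and Spin(7)-instantons.

## 1. Introduction

Let $(N,g)$ be a smooth oriented Riemannian manifold of dimension $n\ge6$, put $m=n-4$, and let $\Omega$ be a smooth closed $m$-form. A connection with compact structure group is an *instanton* if its curvature satisfies
$$*F=-\Omega\wedge F .$$
Examples are trace-free Hermitian Yang–Mills connections on Kähler manifolds, $G_2$-instantons and Spin(7)-instantons. Instantons are Yang–Mills, and on a closed manifold their energy is topological. The Donaldson–Thomas programme [DT, DS] requires an understanding of their limits.

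Let $A_i$ be smooth instantons with locally uniformly bounded energy. By work of Uhlenbeck and Nakajima [Na], along a subsequence $|F_{A_i}|^2\mathrm{vol}$ converges to a measure $\mu$. The set $\Sigma$ where $\mu$ has positive $m$-dimensional density is closed and has locally finite $\mathcal H^m$-measure. Off $\Sigma$, the $A_i$ converge modulo gauge to a smooth instanton $A$.

**Previous results.** Tian [Ti] proved that $\Sigma$ is rectifiable and calibrated. His work and the singularity removal theorem of Tao and Tian [TT] show that the non-removable singularities of $A$ form an $\mathcal H^{n-4}$-null set. See [MR, SU, CW] for related proofs and extensions, and [NV] for the energy identity.

Tian conjectured that this set has codimension at least six [Ti, Conjecture 2]; the formulation for limits is in [Ri, §VIII.4]. For Hermitian Yang–Mills connections the conjecture follows from the theory of reflexive sheaves [BS, Ti]. To our knowledge, no dimension bound below $n-4$ was known for general $G_2$- or Spin(7)-instantons.

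**Theorem 1.1.** *There is a closed set $S\subset\Sigma$ with $\dim_{\mathcal H}S\le n-6$ such that:*

1. *the limiting bundle and the connection $A$ extend smoothly to $N\setminus S$;*
2. *$\Sigma\setminus S$ is a smooth minimal submanifold of dimension $n-4$.*

There is a version for a single singular instanton. A finite-energy instanton on a bundle over $N$ is *admissible* if it is smooth off a closed set of locally finite $\mathcal H^m$-measure.

**Theorem 1.2.** *Let $A$ be an admissible instanton whose Chern–Weil form $\langle F\wedge F\rangle$ is closed as a current. Then its non-removable singular set has Hausdorff dimension at most $n-6$.*

Closedness is asserted for admissible connections in [Ti, Proposition 2.3.1]. We keep it as a hypothesis and do not rely on that proposition. We make no assumption on the comass of $\Omega$.

The bound $n-6$ is attained: pull back the projectivized Fubini–Study connection on $T\mathbb P^2$ to $(\mathbb C^3\setminus0)\times\mathbb R^{n-6}$. We do not address Tian's separate codimension-five conjecture for general stationary Yang–Mills connections.

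**Method.** Ordinary dimension reduction fails at singular points whose tangent measure is a multiple of an $m$-plane. For stationary harmonic maps, the corresponding conjecture was recently disproved [JLY]. We treat these points by unique continuation for the transverse second moment of the energy, using three facts.

- Curvature concentrated within distance $h$ of a submanifold decays like $h^2/\mathrm{dist}^4$, up to a bounded background (§3).
- Closedness of the Chern–Weil form forces the second moments to satisfy the variational identities of a harmonic function, up to controlled errors (§5).
- One Carleman estimate, relative to one minimal submanifold at a well-chosen scale, excludes vanishing to infinite order (§6).

The guiding picture is that the bubbles form a Fueter section [DS, Wa], whose zeros should have codimension two, as in [Ta]. The use of frequency and the subtraction of the average go back to Almgren [Alm], and Lemma 5.1(b) adapts Allard's height bound [All]. Comparison with exact minimal submanifolds, and its link with unique continuation, appears for currents and varifolds in [BD, BDD, BDF].

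## 2. Instanton measures

Let $\mu$ be a Radon measure, and let $f$ be a Borel field of vector-valued 2-forms with $|f|=1$ and $*f=-\Omega\wedge f$. Here $|f|^2=\sum_{j<k}|f_{jk}|^2$. For an $m$-form $\beta$ and vectors $X,Y$, put
$$[\beta]=-*(\beta\wedge\langle f\wedge f\rangle),\qquad T(X,Y)=g(X,Y)-2\langle\iota_Xf,\iota_Yf\rangle .$$
We call $(\mu,f)$ an *instanton measure* if the following hold.

- **(I1)** $\int[d\alpha]\,d\mu=0$ for compactly supported $(m-1)$-forms $\alpha$.
- **(I2)** $\int T:\nabla X\,d\mu=0$ for compactly supported vector fields $X$.
- **(I3)** Off a closed set $\Sigma$ there is a smooth instanton $A$ with $\mu=|F|^2\mathrm{vol}$ and $f=F/|F|$. Set $|F|=\infty$ on $\Sigma$. Locally there are $\varepsilon_*,C>0$ such that, for small $r$,
$$r^{-m}\mu(B_r(z))\le\varepsilon_*\quad\Longrightarrow\quad r^4|F(z)|^2\le Cr^{-m}\mu(B_r(z)).$$

Smooth instantons have these properties; the last is the ε-regularity theorem [Na]. The properties pass to weak limits of the tensor-valued measures $\langle F_{A_i}\otimes F_{A_i}\rangle\mathrm{vol}$, with $f$ a square root of the polar of the limit. This covers Theorem 1.1.

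The theorem of [TT] states that a stationary admissible Yang–Mills connection with small scale-invariant energy on a ball extends smoothly, after a gauge transformation, over a smaller ball. In Theorem 1.2, (I1) is assumed. Property (I2) follows from (I1) and identity (2.2) below, applied on the smooth set. Property (I3) then follows from [TT], with $\Sigma$ the non-removable set.

Call $p\in\Sigma$ *regular* if, near $p$, $\Sigma$ is a smooth minimal $m$-submanifold across which $A$ extends smoothly. Local extensions are unique up to smooth gauge transformations, so they patch. Let $S$ be the closed set of the remaining points of $\Sigma$. Both theorems follow from the next one.

**Theorem 2.1.** *For every instanton measure, $\dim_{\mathcal H}S\le m-2$.*

The statement is local. Constants may depend on the local geometry, the structure group and the local mass of $\mu$.

**Algebraic identities.** Applying the derivation $X^\flat\wedge\iota_Y$ to $-\Omega\wedge\langle f\wedge f\rangle=\mathrm{vol}$ gives
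$$[\Omega]=1,\qquad [X^\flat\wedge\iota_Y\Omega]=T(X,Y).\tag{2.1}$$
Hence $[L_X\Omega]=[\nabla_X\Omega]+T:\nabla X$. By (I1) and (I2), $[\nabla_X\Omega]$ integrates to zero for every $X$. It is tensorial in $X$, so it vanishes, and
$$[L_X\Omega]=T:\nabla X\qquad\mu\text{-a.e.}\tag{2.2}$$

Let $v_1,\dots,v_{m-1}$ be orthonormal, and define $v_*$ by $v_*^\flat=\Omega(v_1,\dots,v_{m-1},\cdot)$. On the five-dimensional orthogonal complement of the $v_j$, the instanton equation reads $f=\pm*(v_*^\flat\wedge f)+O(\sum|\iota_{v_j}f|)$. Therefore
$$|\iota_{v_*}f|+(1-|v_*|)_+\le C\sum_{j<m}|\iota_{v_j}f|.\tag{2.3}$$

**Monotonicity.** Let $d_z$ be the distance from $z$, and put $Z_z=d_z\nabla d_z$. Price's formula [Pr] follows from (I2). It says that $e^{Cr}r^{-m}\mu(B_r(z))$ is nondecreasing and that $d_z^{-m}|\iota_{\nabla d_z}f|^2$ is $\mu$-integrable near $z$. In particular,
$$\mu(B_r(z))\le Cr^m,\qquad \lim_{r\to0}r^{-m-2}\int_{B_r(z)}|\iota_{Z_z}f|^2d\mu=0 .\tag{2.4}$$

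## 3. Decay of curvature

In this section $g$ and $\Omega$ may have been rescaled by any factor at least 1. We use coordinates $z=(x,y)\in\mathbb R^m\times\mathbb R^4$ in which $g$ is within a factor 2 of the Euclidean metric, and we write $\rho=|y|$.

**Lemma 3.1.** *There are $\varepsilon_1,C>0$ with the following property. Let $0<h\le b\le1$, and suppose*
$$\rho^2|F|\le\min(\varepsilon_1,\,b\rho^{-3/2})\quad\text{on }Q=\{|x|<1,\ h<\rho<1\}.$$
*Then $|F(0,y)|\le C(b+h^2\rho^{-4})$ for $h<\rho<1$.*

**Proof.** We may assume that $h$ is small. It suffices to treat $z_0=(0,y_0)$ with $\rho_0=|y_0|\in[8h,1/8]$.

*Step 1: a representation estimate.* Take any Lipschitz gauge on $Q$. Let $\alpha=\chi A$, where $\chi$ vanishes near $\{\rho\le h\}$, equals 1 for $\rho\ge2h$, and satisfies $|d\chi|\le C/h$. The form $\Xi=d\alpha+*(\Omega\wedge d\alpha)$ satisfies
$$|\Xi|\le C(|A|^2+h^{-1}|A|1_{\rho<2h}).$$
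Since $\Omega$ is closed, $d^*d\alpha=d^*\Xi$. So the Hodge Laplacian of $d\alpha$ equals $dd^*\Xi$ on the whole cylinder, including $\{\rho\le h\}$.

In the interior, $d\alpha$ is therefore an order-zero singular integral of $\Xi$, plus a term bounded by $C(\|\alpha\|_{L^1}+\|\Xi\|_{L^1})$. Use $L^2$-boundedness on $B_{\rho_0/2}(z_0)$ and the kernel bound $C|z-z'|^{-n}$ elsewhere. Together with (I3), this gives
$$|F(z_0)|\le C\sup_{B_{\rho_0/2}(z_0)}|A|^2+C\int_Q\frac{|A|^2+h^{-1}|A|1_{\rho<2h}}{(\rho_0+|z|)^n}+C\int_Q|A|.\tag{3.1}$$

*Step 2: a gauge.* Fix $R\in(h,1)$. On the sphere $\Gamma=\{x=0,\rho=R\}$ the curvature is small, so there is a gauge with $|A|\le CR\sup_\Gamma|F|$ [U]. Extend it to $z=(x,\rho\theta)$, $\rho\ge R$, by parallel transport along the segment $\gamma_z:[0,1]\to Q$ from $(0,R\theta)$ to $z$. Then extend it to $\rho<R$ by radial transport at fixed $x$. The variation formula for parallel transport gives
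$$|A(z)|\le CR^2\rho^{-1}\sup_\Gamma|F|+C|z|\int_0^1|F(\gamma_z(t))|\,dt\qquad(\rho\ge R),$$
$$\rho|A(z)|\le CR|A(x,R\theta)|+C\int_\rho^Rt\,|F(x,t\theta)|\,dt\qquad(\rho\le R).$$

*Step 3: a first decay estimate.* Consider first the special case $h=L^{-2}$, $\rho_0=L^{-1}$, assuming only $\rho^2|F|\le\varepsilon\le\varepsilon_1$. The gauge with $R=1/2$ satisfies $\rho|A|\le C\varepsilon\log(2/\rho)$. Thus (3.1) gives
$$\rho_0^2|F(z_0)|\le(CL^{-2}\log L+C_L\varepsilon)\varepsilon\le\tfrac1{16}L^{-3/2}\varepsilon ,\tag{3.2}$$
once we fix $L$ large and then $\varepsilon_1$ small.

In the general case put
$$\beta=1-\max(|x|,\rho),\qquad \varpi=(h/\rho)^{3/2}+b\rho^{3/2}\beta^{-3},\qquad\Lambda=\sup_Q\rho^2|F|/\varpi<\infty .$$
Where $\rho\le Lh$ or $\rho\ge\beta/2L$, the hypothesis bounds the ratio by $C_L$. At any other point, the region $\{|x'-x|<L\rho,\ \rho/L<\rho'<L\rho\}$ lies in $Q$, and on it $\varpi\le8L^{3/2}\varpi(z)$. By (3.2), rescaled, the ratio at $z$ is at most $\Lambda/2$. Hence $\Lambda\le C$. After restricting to half the cylinder and rescaling, we may assume
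$$\rho^2|F|\le C\big((h/\rho)^{3/2}+b\rho^{3/2}\big)\quad\text{on }Q.$$

*Step 4: sharp decay.* Take $R=h^{1/2}b^{-1/3}$, where the two terms agree. Step 2 gives $|A|\le Cb|z|\rho^{-1/2}$ for $\rho\ge R$. Since $|x|R^{1/2}\le|x|^{3/2}+R^{3/2}$, it then gives
$$\rho|A|\le C\big((h/\rho)^{3/2}+b|z|^{3/2}\big)\quad\text{on }Q.$$
Insert this into (3.1), using
$$\int_{\mathbb R^m}(\rho_0+|x|)^{-n}dx=C\rho_0^{-4},\qquad\int_{\rho>h}h^3\rho^{-5}dy=Ch^2,\qquad\int_Q|z|^{3-n}\rho^{-2}\le C .$$
The result is $|F(z_0)|\le C(b+h^2\rho_0^{-4})$. ∎

## 4. Models

Fix $\varepsilon_0=\sqrt{\varepsilon_1}/10$ and a small $\delta_0>0$. Let $p\in\Sigma$, and let $\Pi\subset T_pN$ be an $m$-plane. Write normal coordinates at $p$ as $(z',z'')\in\Pi\times\Pi^\perp$.

For small $r$, an *$r$-model over $\Pi$* is a $g$-minimal graph $z''=\psi(z')$, $|z'|<r$, such that
$$r^{j-1}|\nabla^j\psi|\le\delta_0-r\qquad(1\le j\le10).$$
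Its *width* is
$$\sup_{|z'|,|z''|<r}\Big(|z''-\psi(z')|-(\varepsilon_0-r)|F(z)|^{-1/2}\Big)_+ .$$
The two occurrences of $-r$ provide a little room when $r$ decreases, which is used at the end of §6. Models exist by the implicit function theorem.

Let $H_\Pi(r)$ be the infimum of the widths, and let $H(r)=\inf_\Pi H_\Pi(r)$. Both functions are nondecreasing.

**Lemma 4.1.** *If $p\in S$, then $H(r)>0$ for all small $r$.*

**Proof.** Suppose $H(r)=0$. By compactness there is a model $M$ of width zero near $p$. There $\Sigma\subset M$, and Lemma 3.1 with $h\to0$ shows that $F$ is bounded off $M$.

The stress tensor of $A$ is then bounded and divergence-free off a submanifold of codimension four, so $A$ is stationary. The bundle is trivial off $M$ near $p$, since that region retracts to $S^3$. By [TT], $A$ extends smoothly.

By (I1), $\beta\mapsto\int_M[\beta]\,d\mu$ is now a cycle of locally finite mass supported in $M$. By the constancy theorem it is a constant multiple of $M$. Taking $\beta=\phi\Omega$ shows that $\mu|_M$ has smooth density. By (I3) this density is positive at $p$, so $\Sigma=M$ near $p$. Thus $p$ is regular. ∎

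## 5. Moments near a model

### Conventions

Consider a sequence of $r$-models $M$ with $r\to0$, and rescale each to unit size. Assume that the rescaled widths are at most $h$, where $0<h\to0$. We suppress the sequence index, and all assertions hold far enough along the sequence. Put
$$\delta=r+h^{1/2}+\max_{1\le j\le9}\sup|\nabla^j\psi|,\qquad \ell=h^{1/10}.$$

A quantity is *moderate* if it is at most $h^{-o(1)}$. The sign $\lesssim$ means an inequality up to a moderate factor, whereas $C$ and $O(\cdot)$ always denote uniform bounds. An error is *negligible* if it is $\lesssim h^{21/10}$ times a fixed $C^j$-norm of the test function or field.

Choose a margin $s\in(0,1/2]$ with $1/s$ moderate. We start over $B_{1-s/2}\subset\mathbb R^m$ and shrink this ball finitely many times, so that all conclusions hold over $B_{1-s}$. By interior regularity, every derivative of $\psi$ is moderate there.

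Let $(x,y)$ be Fermi coordinates. Thus $x$ parametrizes $M$ as a graph, and $y$ refers to a smooth orthonormal normal frame. Indices $i,j$ refer to $x$, indices $a,b$ refer to $y$, and $\pi(x,y)=x$. We have $g=g_M+|dy|^2+O(\delta|y|)$.

Lemma 3.1 at scale $s/10$ gives
$$|F|\le C(b+h^2|y|^{-4})\qquad(Ch\le|y|\le s/10)\tag{5.1}$$
with $b=s^{-2}$. If $s=1/2$ and $F\to0$ locally uniformly away from the limit of $M$, it gives (5.1) with some $b\to0$. In either case we fix $b$ so that $b$ and $1/b$ are moderate.

**Change of plane.** By (5.1) with $s=1/2$, there is $c_0>0$ such that $|y|^2|F|\le\varepsilon_0^2/10$ for $Ch\le|y|\le3c_0$. So if part of $M$ is a $c_0r$-model over another plane, its width in the present units is at most $Ch$.

Put
$$Y=y^a\partial_a=\tfrac12\nabla|y|^2,\qquad \mathsf p_{ij}=2\langle\iota_if,\iota_jf\rangle,\qquad\mathsf t=g_M^{ij}\mathsf p_{ij},\qquad\sigma=\sqrt{\mathsf t}+|y| .$$
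Up to $O(\delta|y|^2)$, the tensor $\nabla Y$ is the orthogonal projection onto the fibres of $\pi$, minus $\langle\mathrm{II},Y\rangle$. The latter term is horizontal and traceless. The trace of $T$ over the fibres is $2\sum|\iota_{e_i}f|^2$, where the $e_i$ are an orthonormal basis of their orthogonal complement. Hence
$$T:\nabla Y=\mathsf t+O(\delta|y|\sigma),\qquad T:\nabla Y\ge-C\delta|y|^2 .\tag{5.2}$$

### Local thickness

Say that $M$ is *$k$-thin over $U$* if $|y|^2|F|\le\varepsilon_0^2/10$ whenever $x\in U$ and $k\le|y|\le\ell$. By (5.1), $M$ is $Ch$-thin. Define
$$u_0=\pi_*\big(1_{|y|\le h^{3/4}}|y|^2\mu\big).$$

**Lemma 5.1.** *Let $h^{11/10}\le k\le Ch$.*

*(a) If $M$ is $k$-thin over $B_\ell(x_0)$, then $|F(x_0,y)|\le C(b+k^2|y|^{-4})$ for $k<|y|<\ell$.*

*(b) If $\ell\le\rho\le s$ and $M$ is $k$-thin over $B_{5\rho}(x_0)$, then $M$ is $k'$-thin over $B_\rho(x_0)$, where*
$$k'^2=C\rho^{-m}u_0(B_{4\rho}(x_0))+C(b+\delta)\rho^2k^2+h^{11/5}.$$

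**Proof.** (a) For $k\le|y|\le\ell$, thinness and (5.1) give
$$(|y|/\ell)^{3/2}|y|^2|F|\le C\big(b\ell^2+(h/\ell)^{3/2}\big)\le Cb\ell^2.$$
Apply Lemma 3.1 at scale $\ell$.

Wherever this bound holds, it combines with (2.4) to give
$$\int_{x\in B_t,\ |y|\le h^{2/5}}(|y|+k)^2d\mu\le Ck^2t^m\qquad(t\ge k).\tag{5.3}$$

(b) Let $z=(x_1,y_1)$ lie over $B_\rho(x_0)$, with $0<|y_1|<k$ and $|y_1|^2|F(z)|>\varepsilon_0^2/10$. Fix a smooth nonincreasing $\gamma$ that equals 1 on $[0,1]$ and is supported in $[0,2)$. Put $R=k^{1/2}b^{-1/4}$, $\chi=\gamma(|y|/R)$, and
$$I(t)=t^{-m}\int\gamma(d_z/t)\,\chi|y|^2d\mu,\qquad |y_1|\le t\le\rho .$$
By (I3), $I(|y_1|)\ge c|y_1|^2$. Test (I2) with
$$\chi\big(|y|^2\gamma(d_z/t)Z_z+2\Gamma Y\big),\qquad\Gamma=t^2\int_{d_z/t}^\infty\xi\gamma(\xi)\,d\xi .$$
The two terms containing $T(Y,Z_z)$ cancel. We also have
$$T:\nabla(\gamma Z_z)\ge m\gamma+(d_z/t)\gamma'-C\delta t^2,\qquad \Gamma\,T:\nabla Y\ge-C\delta t^2|y|^2.$$
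The terms containing $d\chi$ are bounded by $Ct^2\mu(B_{2t}(z)\cap\operatorname{supp}d\chi)\le Cbk^2t^{m+2}$. Using (5.3), we get $I'(t)\ge-C(b+\delta)k^2t$.

By (5.1), the region $|y|>h^{3/4}$ contributes $O(h^{5/2})$ to $I(\rho)$. Integrating in $t$ gives $|y_1|<k'$. ∎

### The cutoff

Choose a smooth $\eta$ with $\ell^{-m}1_{B_{4\ell}}\le\eta\le\ell^{-m}1_{B_{5\ell}}$ and $|\nabla\eta|\le C\ell^{-m-1}$. From now on set
$$R(x)^4=b^{-1}\big(\eta*u_0(x)+h^{21/10}\big),\qquad\chi=\gamma(|y|/R(x)),\qquad E=\pi_*(1_{R\le|y|\le2R}\,\mu).$$
By (5.3), $h^{0.53}\le R\lesssim h^{1/2}$ and $|\nabla R|\le1$. Hence $|y||d\chi|\le C$.

Apply Lemma 5.1(b) with $\rho=\ell$, and then Lemma 5.1(a). This gives $|F|\le Cb$ for $R\le|y|\le2R$. Therefore
$$E\le Cb\,(\eta*u_0+h^{21/10})\,dx\lesssim h^2dx .\tag{5.4}$$

Put $\mathbf I(\beta)=\int\chi[\beta]\,d\mu$. For $\alpha$ compactly supported in $x$, (I1) gives
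$$|\mathbf I(d\alpha)|\le C\int_{R\le|y|\le2R}\frac{|\alpha|}{|y|}\,d\mu .\tag{5.5}$$

Write $dx=dx^1\wedge\dots\wedge dx^m$. Let $f^+$ be the self-dual part of the restriction of $f$ to the fibres.

**Lemma 5.2.**

*(a) $\int\chi\sigma^2d\mu\lesssim h^2$.*

*(b) For suitable orientations, $f^+=O(\sigma)$, and there is a constant $\Theta\in[c,C]$ with*
$$\pi_*(\chi[dx]\mu)=(\Theta+O(h^{7/5}))\,dx .$$

*(c) Every point of $M$ is within $Ch$ of a point where $|F|\ge ch^{-2}$.*

**Proof.** (a) Test (I2) with $\phi(x)^2\chi Y$. Use (5.2)–(5.4) and $|T(\nabla\phi,Y)|\le C|\nabla\phi||y|\sigma$, and absorb the term in $\mathsf t$.

(b) Apply (5.5) to $\alpha=\iota_Xdx$, where $X=X^i(x)\partial_i$. It shows that $\pi_*(\chi[dx]\mu)$ has a density whose gradient is $\lesssim h^{1.47}$. This defines $\Theta$, and $|\Theta|\le C$ by (2.4).

Write $\Omega|_M=\omega_0\,dx$. Then $1=[\Omega]=\omega_0[dx]+O(\sigma)$. For $\rho=h^{1/(10m)}$, (I3) gives $\mu(B_\rho(p))\ge\varepsilon_*\rho^m$. By (5.1), only $o(\rho^m)$ of this mass lies where $\chi\ne1$. Integrating over $x\in B_{2\rho}$ and using (a), we obtain $\omega_0(0)\Theta\ge c$.

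Since $|\nabla\omega_0|\le C\delta$ and $\delta_0$ is small, we can orient $M$ so that $\omega_0\ge c$ and $\Theta\ge c$. Orient the fibres compatibly. On the fibres, the instanton equation gives $(1+\omega_0)f^+=O(\sigma)$.

(c) By (b) and (5.1), the set $\{x\in B_h(x_0),\ |y|\le Lh\}$ has mass at least $ch^m$ for a large fixed $L$. ∎

We record the pointwise consequences of (b):

- $T(\partial_a,\partial_b)=O(\sigma)$.
- $[\beta]=O(\sqrt{\mathsf t})$ for a coordinate monomial $\beta$ containing a factor $dy^a$.
- $[\beta]=O(\sigma^2)$ if $\beta$ contains three such factors, or if $\beta$ is $dx^I$ times a constant self-dual 2-form in $dy$.

Give $y^a$ and $dy^a$ *weight* one, and give functions of $x$ and the $dx^i$ weight zero. Let $\beta^{(j)}$ be the weight-$j$ part of the Taylor series of $\beta$ along $M$. Then $L_Y\beta^{(j)}=j\beta^{(j)}$, and $d$ preserves weight.

**Lemma 5.3.** *Let $\phi=\phi(x)$ be a test function.*

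*(a) If $\beta$ has weight at least 2, then*
$$|\mathbf I(\phi\beta)|\le C\|\beta\|_{C^2}\int(|\phi|+|\nabla\phi|)\,d\big(E+\pi_*(\chi|y|\sigma\mu)\big).$$

*(b) If $\beta$ has weight at least 3 and $\|\beta\|_{C^4}\le C$, then $|\mathbf I(\phi\beta)|\le C\int|\phi|\,dE$ up to a negligible error.*

**Proof.** For a function $c$ and a coordinate monomial $\vartheta$,
$$\phi c\,dy^a\wedge\vartheta=d(\phi c\,y^a\vartheta)-y^a\,d(\phi c)\wedge\vartheta.$$
For (a), apply this and (5.5) to the terms with at least two factors $dy$. All other terms are pointwise $O(|y|\sigma)$.

For (b), apply it to the terms with at least three factors $dy$, at the cost $C\int|\phi|\,dE$. Terms that are pointwise $O(|y|\sigma^2)$ are negligible, since their integral is $\lesssim h^{5/2}$. After Taylor expansion, only terms $c(x)\,dx^I\wedge\omega$ remain, where $\omega$ is a 2-form on $\mathbb R^4$ with linear coefficients.

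The self-dual part of $\omega$ contributes $O(|y|\sigma^2)$. For the anti-self-dual part, the 1-form $\alpha=-\frac16d^*(|y|^2\omega^-)$ on $\mathbb R^4$ has quadratic coefficients and satisfies $(d\alpha)^-=\omega^-$. So we may replace $\omega$ by $d\alpha$ and integrate by parts again. The error from (5.5) is $\lesssim h^{5/2}$, and the remaining integrand is $O(|y|^2\sigma)$. ∎

### Centring

**Proposition 5.4.** *There is a minimal graph $M'=\operatorname{graph}\psi'$, with $\|\psi'-\psi\|_{C^j}\lesssim h$ for every $j$, such that for some fixed $j_0$ and all test forms $\beta$,*
$$\Big|\mathbf I(\beta)-\Theta\int_{M'}\beta\Big|\lesssim h^{7/5}\|\beta\|_{C^{j_0}} .\tag{5.6}$$

*Moreover, let $\psi_1$ be a model over the same plane, of rescaled radius $\rho\le1$ and width at most $k\in[h^{11/10},h]$. Let $0<s_1<\rho$ with $1/s_1$ moderate. Then, over the part of $B_{\rho-s_1}$ in our domain, $|\psi_1-\psi'|\le Ck$ and $M'$ is $Ck$-thin.*

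**Proof.** *Step 1: the barycentre.* Let $\bar y=\pi_*(\chi\,y\,[dx]\mu)$, regarded as a measure-valued normal field. Its mass is $O(h)$. For any $m$-form $\beta$,
$$\beta^{(1)}=d\,\iota_Y\beta^{(1)}+y^a\,\pi^*\big(\iota_ad\beta|_M\big).$$
Hence (5.5), Lemma 5.2 and Lemma 5.3(a) give
$$\Big|\mathbf I(\beta)-\Theta\int_M\beta-\int_M\iota_{\bar y}d\beta\Big|\lesssim h^{7/5}\|\beta\|_{C^3}.\tag{5.7}$$

*Step 2: the barycentre is almost a Jacobi field.* Take an orthonormal frame with the $e_a$ tangent to the fibres and the $e_i$ orthogonal to them. Put $\upsilon=e^1\wedge\dots\wedge e^m$. For a test field $X=\xi^a(x)\partial_a$, let $B=\frac12L_Xg$ and
$$\beta_\xi=\sum_iB_{ii}\,\upsilon+2\sum_{i,a}B_{ia}\,e^a\wedge\iota_{e_i}\upsilon .$$
By Lemma 5.2(b), $[\upsilon]=1+O(\sigma^2)$ and $\upsilon\wedge f=-*f+O(\sigma)$. The computation proving (2.1) then gives $[e^a\wedge\iota_{e_i}\upsilon]=T_{ia}+O(\sigma^2)$. Also $T_{ij}=\delta_{ij}+O(\sigma^2)$, $T_{ab}=O(\sigma)$ and $B_{ab}=O(|y||\xi|)$. Thus
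$$T:\nabla X=[\beta_\xi]+O(\sigma^2\|\xi\|_{C^1}).$$
Testing (I2) with $\chi X$ gives $|\mathbf I(\beta_\xi)|\lesssim h^{7/5}\|\xi\|_{C^1}$.

For a smooth normal field $v$, let $M_t$ be the normal graph of $tv$. By the definition of $\beta_\xi$,
$$\beta_\xi|_{M_t}=\big(\operatorname{div}_{M_t}X+O(t^2)\big)\mathrm{vol}_{M_t}.$$
The first variation formula and its derivative at $t=0$ give
$$\int_M\beta_\xi=0,\qquad\int_M\iota_vd\beta_\xi=-\int_M\langle v,\mathcal J\xi\rangle,$$
where $\mathcal J$ is the Jacobi operator of $M$. By (5.7), the distribution $e=\mathcal J\bar y$ satisfies $|e(\xi)|\lesssim h^{7/5}\|\xi\|_{C^4}$.

*Step 3: construction of $M'$.* Since $\delta_0$ is small, $\mathcal J$ has a Dirichlet Green operator $\mathcal G$ on our ball. Let $\zeta$ be a cutoff equal to 1 on a slightly smaller ball, and define $e_1(\phi)=e(\zeta\mathcal G\phi)$. Then $|e_1(\phi)|\lesssim h^{7/5}\|\phi\|_{C^4}$, and $v=(\bar y-e_1)/\Theta$ solves $\mathcal Jv=0$ where $\zeta=1$.

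Interior estimates give $\|v\|_{C^j}\lesssim h$ for all $j$. So the normal graph of $v$ has mean curvature $\lesssim h^2$ in every $C^j$. The contraction principle for the Dirichlet problem corrects it, by an amount $\lesssim h^2$, to a minimal graph $M'$. Then
$$\Big|\int_{M'}\beta-\int_M\beta-\int_M\iota_vd\beta\Big|\lesssim h^2\|\beta\|_{C^2},$$
and (5.6) follows from (5.7).

*Step 4: comparison.* By Lemma 5.2(c), $|\psi_1-\psi|\le Ch$ in the stated region. Put $d_1=|z''-\psi_1(z')|$. Lemma 3.1, applied to $\psi_1$, gives
$$|F|\le h^{-o(1)}+Ck^2d_1^{-4}\qquad(Ck\le d_1\le2\ell).\tag{5.8}$$

Let $\phi$ be a smooth kernel of integral one, centred at a given point, at scale $h^{1/(10(m+j_0))}$. Choose it with a large fixed number of vanishing moments. Apply (5.6) to the components of $\beta=\phi(z')(z''-\psi_1(z'))\,dz'$. By (5.8) and (2.4), $|\mathbf I(\beta)|\le Ck$. Hence $|\int\phi\,(\psi'-\psi_1)|\le Ck$.

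All derivatives of $\psi'-\psi_1$ are moderate. With enough vanishing moments, this integral differs from the value at the centre by at most $h^2$. Thus $|\psi'-\psi_1|\le Ck$, and (5.8) gives thinness. ∎

Taking $\psi_1=\psi$ gives $|\psi'-\psi|\le Ch$. So (5.1), and hence Lemmas 5.1–5.3, also hold for $M'$. The cutoffs built from $M$ and $M'$ differ only on a set of mass $O(h^{9/5})$, so (5.6) holds with either one.

**From now on we replace $M$ by $M'$ and call it the centred model.**

### The moment identities

Define measures on $M$ by
$$u=\pi_*\big(\chi\max(|y|^2,2|\iota_Yf|^2)\mu\big),\qquad q_i=\pi_*(\chi T(\partial_i,Y)\mu),\qquad P_{ij}=\pi_*(\chi\mathsf p_{ij}\mu),$$
and put $\mathcal E=E+\delta\,\pi_*(\chi|y|\sigma\mu)$. Since $T(\partial_i,Y)=-2\langle\iota_if,\iota_Yf\rangle$,
$$\begin{pmatrix}u&q^T\\ q&P\end{pmatrix}\ge0 .\tag{5.9}$$
These measures behave like $|w|^2$, $w\cdot dw$ and $dw\otimes dw$ for a vector-valued harmonic function $w$. In the next statement, differential operators are those of $g_M$.

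**Proposition 5.5.** *Up to negligible errors, for test functions $\phi$ and test fields $X$ on $M$:*

$$\int\operatorname{div}X\;u+2\int q(X)=0,\tag{A}$$

$$\Big|\int q(\nabla\phi)+\int\phi\operatorname{tr}P\Big|\le C\int|\phi|\,\mathcal E+C\delta\int|\nabla\phi|\,u,\tag{B}$$

$$\Big|\int P:\nabla X-\tfrac12\int\operatorname{div}X\operatorname{tr}P\Big|\le C\int(|X|+|\nabla X|)\,\mathcal E+C\delta\int|X|\operatorname{tr}P,\tag{C}$$

$$\int|\phi|\,\mathcal E\le C(b+\delta)\int|\phi|\,u+C\delta\Big(\int|\phi|\,u\int|\phi|\operatorname{tr}P\Big)^{1/2}.\tag{D}$$

*Moreover, for every unit vector field $v$, up to a measure of mass $O(h^{8/3})$,*
$$P(v,v)\le(1-c)\operatorname{tr}P+C\delta u.\tag{E}$$

**Proof.** Extend $X$ to the tube as $X^i(x)\partial_i$.

For (A), test (I2) with $\chi|y|^2X$. We have $T:\nabla X=\operatorname{div}_MX+O(\sigma\|X\|_{C^1})$ and $2|\iota_Yf|^2=|y|^2(1+O(\sigma))$. All errors are $\lesssim h^{5/2}\|X\|_{C^1}$.

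For (B), test (I2) with $\phi\chi Y$ and use (5.2). The ambient and intrinsic gradients of $\phi$ differ by $O(\delta|y||\nabla\phi|)$.

For (D), use (5.4), the inequality $u_0\le u$, and Cauchy–Schwarz. Removing the convolution in (5.4) costs at most $Cb\ell h^2\|\phi\|_{C^1}$, which is negligible.

For (C) and (E), we first show that the forms $\alpha_a=\iota_a\Omega|_M$ are small. By (2.1) and the symmetry of $T$, the form
$$\beta=dx^i\wedge\iota_a\Omega-\partial_a^\flat\wedge\iota_{\nabla x^i}\Omega$$
has $[\beta]=0$. Its restriction to $M$ is $dx^i\wedge\alpha_a$. By (5.6), $\alpha_a$ is $\lesssim h^{7/5}$ in the dual of $C^{j_0}$. All its derivatives are moderate, so interpolation gives
$$\|\alpha_a\|_{C^2}\le h^{4/3}.\tag{5.10}$$

Apply (2.3) to a basis of $v^\perp\subset TM$, extended to the tube and orthonormalized. Then $v_*=\pm c'v+O(h^{4/3}+\delta|y|)$ with $c'\ge c$. This gives (E).

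Since $\Omega$ is closed, $\Omega^{(1)}=d(y^a\alpha_a)$. By (5.10), $[\Omega^{(1)}]$ and $[\partial_i\Omega^{(1)}]$ are $O(h^{4/3}\sigma)$. Their contributions below are therefore negligible.

Put $\Omega'=\Omega-\Omega^{(0)}$. The fibrewise Poincaré lemma gives $\Omega'=d\alpha$ with $|\alpha|+|\partial_i\alpha|\le C|y|$. By (5.5),
$$|\mathbf I(L_X\Omega')|=|\mathbf I(dL_X\alpha)|\le C\int(|X|+|\nabla X|)\,dE .$$
On the other hand, $dX^i\wedge\iota_i\Omega^{(0)}=(\partial_iX^i)\Omega^{(0)}$. So (2.1) gives
$$[L_X\Omega']=X^i[\partial_i\Omega']+(\partial_iX^i)[\Omega']-g_M^{jk}\,\partial_jX^i\,\mathsf p_{ki}+O(\delta|y|\sigma|\partial X|).$$

In the first term, $\partial_i\Omega'-\partial_i\Omega^{(1)}$ has weight at least 2 and $C^2$-norm $O(\delta)$. Lemma 5.3(a) bounds its contribution. For the second term, note that
$$\Omega'-\tfrac12L_Y\Omega-\tfrac12\Omega^{(1)}\quad\text{has weight at least }3,$$
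because the weight-two terms cancel exactly. By Lemma 5.3(b), (2.2) and (5.2), we may therefore replace $[\Omega']$ by $\mathsf t/2$, with the errors allowed in (C). Replacing coordinate derivatives by covariant ones costs $C\delta\int|X|\operatorname{tr}P$. This proves (C). ∎

## 6. Finite order of vanishing

**Proposition 6.1.** *If $p\in S$, there is $K<\infty$ such that $H(2^{-j})\ge2^{-Kj}$ for infinitely many $j$.*

**Proof.** Suppose instead that $H(r)=O(r^\infty)$, meaning $O(r^K)$ for every $K$.

*Step 1: a fixed plane.* Choose $2^{-j}$-models $M_j$ of width at most $2H(2^{-j})$. By Lemma 5.2(c), consecutive models are $O(r^\infty)$-close on a ball of radius comparable to $r=2^{-j}$. By interior regularity and interpolation, the same holds for all derivatives.

Hence their tangent planes near $p$ converge to a plane $\Pi$. On balls of radius $c2^{-j}$, the $M_j$ are graphs over $\Pi$ with slope $O(2^{-j})$ and uniformly bounded unscaled $C^{10}$-norm. The change-of-plane remark in §5 gives $H_\Pi(r)=O(r^\infty)$.

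Now take any sequence of $r$-models over $\Pi$ with width $O(r^\infty)$. By Lemma 5.2(c), each is $O(r^\infty)$-close, over all of $B_r$, to an $M_j$ with $2^{-j}$ comparable to a large fixed multiple of $r$. Interpolating with the $C^{10}$ bounds shows that such models have $\delta=O(r)$.

*Step 2: choice of scale.* Put $L(t)=-\log H_\Pi(e^{-t})$ and $\varphi(t)=t-\sqrt t$, for $t\ge t_0$ with $t_0$ large. By Lemma 4.1, $L$ is finite, and $L(t)/t\to\infty$. So
$$\Psi(\tau)=\sup_{t\ge t_0}\big(\varphi(t)-L(t)/\tau\big)$$
is finite and increases to infinity.

For $\tau=2^j$, choose $t_*$ minimizing $L-\tau\varphi$ to within 1, and put $L_*=L(t_*)$. Then $t_*\to\infty$ and
$$\Psi(\tau/2)\ge\Psi(\tau)-(L_*+1)/\tau .$$
If $L_*\le\tau^{9/10}t_*$ for all large $j$, then $t_*\le3\Psi(\tau)$ and $\Psi(\tau/2)\ge(1-C\tau^{-1/10})\Psi(\tau)$. This would make $\Psi$ bounded. So we can pass to a sequence $\tau\to\infty$ with $L_*\ge\tau^{9/10}t_*$.

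Put $w=t_*^{7/8}\tau^{-1/4}$ and $\lambda=\tau\varphi''(t_*)=\tau t_*^{-3/2}/4$. Writing $\ll$ when the ratio tends to zero,
$$w\ll t_*\ll L_*,\qquad\log(\tau t_*)\ll\lambda w^2\ll\tau w\ll L_* .\tag{6.1}$$

Rescale at $r=e^{-t_*+2w}$, and define
$$k(t)=r^{-1}\exp\big(-L_*-\tau(\varphi(t)-\varphi(t_*))\big),\qquad k_*=k(t_*).$$
In these units, the infimal width at radius $e^{-t}/r$ is less than $3k(t)$, and at $t=t_*$ it equals $k_*$.

Apply §5 to an $r$-model of width at most $h=3k(t_*-2w)$, with $s=\min(w,1)/4$ and $b=s^{-2}$. By (6.1), the quantities $\tau$, $1/s$, $1/r$ and $e^{\tau w}$ are moderate. Also $k(t)=h^{1+o(1)}$ for $|t-t_*|\le2w$.

On the centred model put $t=-\log(r|x|)$, and work in the window $|t-t_*|\le w$. There $|x|\le e^{-w}\le1-2s$, and
$$b|x|^2\le Cw^{-2}\ll\lambda,\qquad\delta\tau\ll\lambda .\tag{6.2}$$

By the comparison in Proposition 5.4, the centred model is $Ck(t)$-thin over $B_{|x|(1+10/\tau)}$. For $\rho=|x|/\tau$, (5.3) bounds $u$ over $B_{2\rho}(x)$. Then (B) with a squared cutoff, (D) and (5.9) bound $P$:
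$$u(B_\rho(x))+\rho^2\operatorname{tr}P(B_\rho(x))\le Ck(t)^2\rho^m .\tag{6.3}$$

*Step 3: a Carleman estimate.* Put
$$\Phi(t)=\tau(\varphi(t)-\varphi(t_*))-\tfrac\lambda4(t-t_*)^2,\qquad V=e^{2\Phi}.$$
In the window,
$$\tau/3\le\Phi'\le2\tau,\qquad\lambda/4\le\Phi''\le\lambda,\qquad Vk^2=k_*^2e^{-\lambda(t-t_*)^2/2}.$$
Let $\zeta(t)\in[0,1]$ be supported in the window and equal to 1 for $|t-t_*|\le w/2$, with $|\zeta^{(j)}|\le C_jw^{-j}$. Set
$$U=\int\zeta V|x|^{-m}u,\qquad D=\int\zeta V|x|^{2-m}\operatorname{tr}P,\qquad\mathcal N=k_*^2e^{-\lambda w^2/10}.$$

By (6.3), every term below in which $\zeta$ is differentiated is at most $C\tau^Cwk_*^2e^{-\lambda w^2/8}$, which is $O(\mathcal N)$ by (6.1). All test functions have moderate norms, so negligible errors are also $O(\mathcal N)$.

Identities (A) and (B) give
$$\int\phi\operatorname{tr}P=\tfrac12\int\Delta\phi\;u+O\Big(\int|\phi|\,\mathcal E+\delta\int|\nabla\phi|\,u+\mathcal N\Big).\tag{6.4}$$
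Take $\phi=\zeta V|x|^{2-m}$ and use (D). This yields
$$D\le C\tau^2U+C\mathcal N,\qquad\int\zeta V|x|^{2-m}\mathcal E\le C(w^{-2}+\delta\tau)U+C\mathcal N .$$
Write $\equiv$ for equality up to $o(\lambda)U+O(\mathcal N)$. By (6.2), the last integral, $\delta\tau U$ and $\delta D/\tau$ are all $\equiv0$.

Let $Z=\frac12\nabla|x|^2$ and $a=|Z|^2/|x|^2$, computed in $g_M$. Then
$$\nabla Z=\mathrm{Id}+O(\delta),\qquad \nabla t=-Z/|x|^2,\qquad |\nabla^j(a-1)|\le C\delta|x|^{-j}\quad(j\le2).$$
Let $W(t)$ solve $W'+(m-2)W=V$ with $W(t_*-w)=0$. Then $0\le W\le CV/\tau$, $|W'|\le CV$ and $|W''|\le C\tau V$. Moreover,
$$\nabla(|x|^{2-m}WZ)=|x|^{2-m}\Big(W\,\mathrm{Id}-V\frac{Z\otimes Z}{|x|^2}+O(\delta W)\Big),$$
$$\Delta(|x|^{2-m}aW')=|x|^{-m}\big(a^2V''+O(\delta\tau V)\big).$$
Apply (C) with $X=\zeta|x|^{2-m}WZ$, and then (6.4):
$$\int\zeta V|x|^{-m}P(Z,Z)\equiv\tfrac12\int\zeta|x|^{2-m}aW'\operatorname{tr}P\equiv\tfrac14\int\zeta a^2V''|x|^{-m}u .$$
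Apply (A) with $X=\zeta aV\Phi'|x|^{-m}Z$:
$$-2\int\zeta aV\Phi'|x|^{-m}q(Z)\equiv-\int\zeta a^2(V\Phi')'|x|^{-m}u .$$
Now $\frac14V''-(V\Phi')'+V\Phi'^2=-\frac12\Phi''V$. So positivity (5.9) gives
$$0\le\int\zeta V|x|^{-m}\big(P(Z,Z)-2a\Phi'q(Z)+a^2\Phi'^2u\big)\equiv-\tfrac12\int\zeta a^2\Phi''V|x|^{-m}u .$$
Therefore $\lambda U\le C\mathcal N$. By (6.1), $\tau^mU=o(k_*^2)$.

*Step 4: a better model.* For $t_*\le t\le t_*+w/4$, apply Lemma 5.1(b) with $\rho=|x|/\tau$. On the balls involved, $\zeta=1$ and $V\ge c$. Also $(b+\delta)\rho^2\to0$. So the centred model is $o(k_*)$-thin over $B_\rho(x)$.

For $t\ge t_*+w/4$ it is $Ck(t_*+w/4)$-thin, and this is also $o(k_*)$. Thus it is $o(k_*)$-thin over the ball of radius $(1+1/\tau)e^{-2w}$.

Put $r_*=e^{-t_*}$. The quantity $1/(r-r_*)$ is moderate, and $\|\psi'-\psi\|_{C^{10}}\lesssim h$. So the centred model restricts to an $r_*$-model.

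We compute its width. Let $d'=|z''-\psi'(z')|$. By thinness, points with $d'\le\ell/2$ contribute $o(k_*)$. At points with $d'>\ell/2$, the width bound for the original model gives $(\varepsilon_0-r)|F|^{-1/2}\ge d'-Ch$. Since $(r-r_*)\ell\gg h$, this implies $(\varepsilon_0-r_*)|F|^{-1/2}\ge d'$. These points contribute nothing.

The width is therefore $o(k_*)$, contradicting the definition of $k_*$. ∎

## 7. The limiting system

**Lemma 7.1.** *Let $(u,q,P)$ be Radon measures on a ball of $\mathbb R^m$ that satisfy (5.9), with $u\ne0$ and*
$$\nabla u=2q,\qquad\operatorname{div}q=\operatorname{tr}P,\qquad\operatorname{div}P=\tfrac12\nabla\operatorname{tr}P,\qquad P\le(1-c)(\operatorname{tr}P)\,\mathrm{Id},$$
*where $c>0$. Let $\alpha>0$. Then the set of points $x_0$ with $u(B_\rho(x_0))=O(\rho^{m+\alpha})$ has Hausdorff dimension at most $m-2$.*

**Proof.** The function $u$ is nonnegative and subharmonic. Fix a centre $x_0$. Let $\bar u,\bar q,\bar P$ be the spherical means of $u$, $q(x-x_0)$ and $P(x-x_0,x-x_0)$, and let a dot denote $\rho\,d/d\rho$.

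For smooth triples, the divergence theorem gives
$$\dot{\bar u}=2\bar q,\qquad\bar q=\frac{\rho^{2-m}}{|S^{m-1}|}\int_{B_\rho}\operatorname{tr}P,\qquad(m-2)\int_{B_\rho}\operatorname{tr}P=\rho\int_{\partial B_\rho}(\operatorname{tr}P-2P_{\rho\rho}).$$
Hence
$$\dot{\bar u}=2\bar q,\qquad\ddot{\bar u}=4\bar P .\tag{7.1}$$
Since $\bar q^2\le\bar u\bar P$, the function $\log\bar u$ is convex in $\log\rho$.

The hypotheses are preserved by mollification. So log-convexity holds in general, and (7.1) holds in distributions. In particular $u$ vanishes on no ball, since otherwise a chain of balls would give $u=0$. The frequency
$$\nu(x_0,\rho)=\tfrac12\log_2\frac{\bar u(\rho)}{\bar u(\rho/2)}$$
decreases to a limit $\nu(x_0)$ as $\rho\to0$. On the set in question, $\nu\ge\alpha/2$.

Suppose this set has dimension greater than some $\kappa>m-2$. By the theorems of Frostman, Egorov and Lusin, it contains a compact set $K$ with $\mathcal H^\kappa(K)>0$ on which the convergence is uniform and $\nu$ is continuous.

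Choose $x_0\in K$ and $r_i\to0$ with $\mathcal H^\kappa_\infty(K\cap B_{r_i}(x_0))\ge cr_i^\kappa$. Rescale at these radii and divide by $\bar u(r_i)$. The frequency bound and $\operatorname{tr}P=\frac12\Delta u$ give local mass bounds. A subsequence converges to a nonzero triple on $\mathbb R^m$ satisfying the same hypotheses. The rescaled sets converge to a set $K_\infty\ni0$ with $\mathcal H^\kappa_\infty(K_\infty)>0$.

About each $x_1\in K_\infty$, the limit has $\bar u=c(x_1)\rho^{2\nu}$, where $\nu=\nu(x_0)>0$. By (7.1), $\bar P-2\nu\bar q+\nu^2\bar u=0$. Thus $(-\nu,x-x_1)$ is a null vector of the nonnegative matrix measure (5.9).

Subtracting the null vector for $x_1=0$ gives $Px_1=0$. The set $K_\infty$ spans at least $m-1$ dimensions, so $P$ has rank at most one. The last hypothesis forces $P=0$. Then $q=0$ and $u$ is constant, which contradicts $\nu>0$. ∎

## 8. Proof of Theorem 2.1

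We need scales at which $S$ is large and $H$ is doubling. The following lemma supplies enough of the former.

**Lemma 8.1.** *If $K\subset\mathbb R^n$ is compact and $\dim_{\mathcal H}K>\kappa>0$, there are $p\in K$ and $c>0$ such that*
$$\{j:\ \mathcal H^\kappa_\infty(K\cap B_{2^{-j}}(p))\ge c\,2^{-j\kappa}\}$$
*has positive lower density in $\mathbb N$.*

**Proof.** Assume that $K$ lies in a unit dyadic cube, and choose $\theta>0$ with $\kappa+n\theta<\dim_{\mathcal H}K$. Call a dyadic cube $Q$, of side $l(Q)$, *light* if $K\cap Q$ is covered by disjoint proper dyadic subcubes $Q'$ with $\sum l(Q')^\kappa\le l(Q)^\kappa$. Otherwise call it *heavy*. A heavy cube satisfies $\mathcal H^\kappa_\infty(K\cap Q)\ge c\,l(Q)^\kappa$.

Form a tree in which the children of a light cube are such a cover, and the children of a heavy cube are its $2^n$ dyadic children. Give $Q$ the weight $l(Q)^\kappa2^{-nJ}$, where $J$ is its number of heavy proper ancestors in the tree. The total weight of the children never exceeds that of the parent. So every disjoint family of tree cubes has total weight at most 1.

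Suppose that at every point of $K$ the heavy generations have lower density less than $\theta$. Then every point lies in arbitrarily small tree cubes with $J\le\theta\log_2(1/l(Q))$. These have weight at least $l(Q)^{\kappa+n\theta}$. Taking maximal such cubes below any given size gives $\mathcal H^{\kappa+n\theta}(K)<\infty$, a contradiction. ∎

Suppose now that $\dim_{\mathcal H}S>\kappa>m-2$. By the theorems of Frostman and Egorov, there is a compact $K\subset S$ with $\dim_{\mathcal H}K>\kappa$ on which the limit in (2.4) is uniform. Choose $p\in K$ by Lemma 8.1, and put $L_0=100/c_0$.

By Proposition 6.1, for infinitely many $J$ the number of $j\le J$ with $H(L_02^{-j})>\Lambda H(2^{-j})$ is at most $CJ/\log\Lambda$. For a large fixed $\Lambda$, we therefore find $r_i\to0$ with
$$\mathcal H^\kappa_\infty(K\cap B_{r_i}(p))\ge cr_i^\kappa,\qquad H(L_0r_i)\le\Lambda H(r_i).\tag{8.1}$$

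**Step 1: the tangent measure is a plane.** Rescale at $r_i$ and pass to a limit $(\mu_\infty,f_\infty)$. It satisfies (I2) and the algebraic instanton equation, and $\mu_\infty(B_\rho)=\theta\rho^m$ for some $\theta>0$. The rescaled sets $K$ converge to a set $K_\infty\ni0$ spanning at least $m-1$ dimensions.

Uniformity in (2.4) gives $\iota_{z-z_1}f_\infty=0$ for every $z_1\in K_\infty$. Subtracting the identity for $z_1=0$ gives $\iota_{z_1}f_\infty=0$. By (2.3), there is an $m$-plane $\Pi$ with $\iota_vf_\infty=0$ for all $v\in\Pi$.

Testing (I2) with $\phi v$ shows that $\mu_\infty$ is invariant under translations along $\Pi$. Since $\rho^{-m}\mu_\infty(B_\rho)$ is constant, $\mu_\infty$ is supported on $\Pi$.

By (I3), the rescaled curvatures tend to zero locally uniformly off $\Pi$. Minimal graphs converging to $\Pi$ then show that $H(L_0r_i)=o(r_i)$.

Choose $L_0r_i$-models of width at most $2H(L_0r_i)$. By Lemma 5.2(c) and interior regularity, their rescalings converge smoothly to $\Pi$ in the interior. Write them as graphs over $\Pi$ at radius $r=100r_i$, and rescale $r$ to 1. Section 5 now applies with
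$$h=CH(L_0r_i)/r,\qquad s=\tfrac12,\qquad\delta\to0,\qquad b\to0 .$$
Pass to the centred models.

**Step 2: a nonzero limit.** By (5.3), (B), (D) and (5.9), the measures $h^{-2}(u,q,P)$ are locally bounded on $B_{1/2}$. Let $(u_\infty,q_\infty,P_\infty)$ be a subsequential limit. By Proposition 5.5, it satisfies the equations and inequalities of Lemma 7.1.

Suppose $u_\infty=0$. By Lemma 5.1(b), the centred models are then $o(h)$-thin over $B_{1/50}$. By (5.1), $|y|^2|F|\to0$ uniformly for $\ell\le|y|\le1/20$. Their width at radius $1/100$ is therefore $o(h)$, contrary to (8.1). Hence $u_\infty\ne0$.

**Step 3: singular points give zeros.** The rescaled sets $K\cap B_{r_i}(p)$ lie in $\{|y|\le Ch\}$ and have $\mathcal H^\kappa_\infty$-content at least $c$. Keep only those points whose projection $x$ satisfies
$$\operatorname{tr}P(B_\rho(x))\le\Lambda_1h^2\rho^\kappa\qquad(h\le\rho\le1/10).\tag{8.2}$$
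By the Vitali covering lemma, the discarded points have content at most $C/\Lambda_1$. So for large $\Lambda_1$, the closures of the remaining sets subconverge to a set $K'\subset\Pi$ with $\mathcal H^\kappa_\infty(K')>0$.

Let $z_i=(x_i,y_i)$ be retained points with $x_i\to x_\infty\in K'$. Define
$$v=\pi_*\big(\gamma(|y|/h^{3/4})\,|y-y_i|^2\,[dx]\,\mu\big).$$
Apply (I1) to $\gamma(|y|/h^{3/4})|y-y_i|^2\iota_Xdx$. It shows that $v$ is a BV function with
$$|Dv|\le C\pi_*\big(\chi\,(|y|+h)\sqrt{\mathsf t}\,\mu\big).$$
By (5.3), (8.2) and Cauchy–Schwarz,
$$\rho^{1-m}|Dv|(B_\rho(x_i))\le Ch^2\rho^\alpha,\qquad\alpha=\tfrac12(\kappa-m+2)>0,$$
for $h\le\rho\le1/10$. Let $v_\rho$ be the mean of $v$ over $B_\rho(x_i)$. Summing the Poincaré inequality over dyadic scales gives
$$|v_\rho-v_h|\le Ch^2\rho^\alpha .\tag{8.3}$$

We claim that $v_h=o(h^2)$. Fix a large $L$. By (5.1), the region $|y|\ge Lh$ contributes at most $(CL^{-2}+o(1))h^2$ to $|v_h|$. In the rest of the region over $B_h(x_i)$,
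$$Z_{z_i}=(x-x_i)\cdot\partial_x+(y-y_i)\cdot\partial_y+o(h).$$
Since $T(\partial_a,\partial_b)=O(\sigma)$, it follows that
$$|y-y_i|^2\le C|\iota_{Z_{z_i}}f|^2+C_Lh^2(\sigma+o(1)).$$
The first term integrates to $o(h^{m+2})$, by uniformity in (2.4). So does the second, because (8.2) gives $\int\mathsf t\,d\mu\le\Lambda_1h^{2+\kappa}=o(h^m)$ on this region. Letting $L\to\infty$ proves the claim.

Finally, expand $|y-y_i|^2=|y|^2-2y_i\cdot y+|y_i|^2$ in $h^{-2}v$. By (5.1), replacing the cutoff by $\chi$ does not change the limit. The three terms behave as follows.

- The first converges to $u_\infty$.
- The second tends to zero, by (5.6) with $\beta=\phi\,y^adx$.
- The third has a nonnegative limit, by Lemma 5.2(b).

Hence (8.3) gives
$$u_\infty(B_\rho(x_\infty))\le C\rho^{m+\alpha}\qquad\text{for all }x_\infty\in K'.$$
Since $\dim_{\mathcal H}K'\ge\kappa>m-2$, this contradicts Lemma 7.1. Theorem 2.1 follows, and with it Theorems 1.1 and 1.2. ∎
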